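\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\la{\lambda}
\def\La{\Lambda}
\def\rk{\mathrm{rk}}
\newcommand{\ip}[2]{\langle #1 , #2 \rangle}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title{An intersection theorem for Parseval wavelets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the spaces of negative dilates of a Parseval wavelet have trivial intersection. This answers a question of Baggett from 1999, and it holds in every dimension, for any finite number of generators and for every real expansive dilation matrix. Regarding the scales of a wavelet as positive forms, we bound the rank of a sum of scales by means of the Radon--Nikodym derivatives of its terms. For integer dilations we obtain a sharp bound on the multiplicity function, and every Parseval wavelet determines a generalized multiresolution analysis. We also characterize the dilations that admit compactly supported Parseval wavelets.
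\end{abstract}

\section{Introduction}

The Wold decomposition splits an isometry into a pure part and a unitary part, the latter acting on the intersection of the ranges of its powers. A basic example arises in wavelet theory. Let $A$ be a real $n\times n$ matrix which is \emph{expansive}, \emph{i.e.} all of its eigenvalues have modulus greater than one, and set $b:=|\det A|$. Dilation and translation act unitarily on $L^2(\R^n)$ by $Df=b^{1/2}f(A\,\cdot)$ and $T_mf=f(\cdot-m)$. A finite family $\Psi=(\psi_1,\dots,\psi_q)$ in $L^2(\R^n)$ is a \emph{Parseval wavelet} if
$$ \sum_{l=1}^q\sum_{j\in\Z}\sum_{m\in\Z^n}|\ip{D^jT_m\psi_l}{f}|^2=\|f\|^2,\qquad f\in L^2(\R^n). $$
Its \emph{spaces of negative dilates} are the closed linear spans
$$ V_j:=\bigvee\{D^iT_m\psi_l \mid i<j,\ m\in\Z^n,\ 1\le l\le q\}=D^jV_0. $$
They increase with $j$ and have dense union. The restriction of $D^{-1}$ to $V_0$ is an isometry, which is pure exactly when $\bigcap_jV_j=\{0\}$.

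If $A$ has integer entries, then $V_0$ is \emph{shift-invariant}, that is, invariant under $T_m$ for all $m\in\Z^n$. The sequence $(V_j)$ then satisfies all the axioms of a \emph{generalized multiresolution analysis} (GMRA) in the sense of Baggett, Medina and Merrill \cite{BMM}, except possibly that of trivial intersection. For an orthonormal wavelet this last axiom is immediate, since distinct scales are orthogonal. In 1999, L. Baggett asked whether it holds for every Parseval wavelet; see \cite{Bow-Baggett}. The most recent account of the problem known to us is \cite{BR-open}. There it is open already for $n=q=1$ and $A=2$, as is the weaker question of whether $V_0$ can be all of $L^2(\R)$.

M. Bownik and Z. Rzeszotnik showed that there are wavelet frames, with frame bounds arbitrarily close to one, for which $V_0=L^2(\R)$ \cite{BR-mra}. They also proved that a compactly supported dyadic Parseval wavelet comes from a multiresolution analysis, provided that the intersection is trivial. For integer dilations, Bownik proved that the intersection is trivial unless the multiplicity function of $V_0$ is infinite almost everywhere \cite{Bow-int}. The difficulty is therefore to bound a rank. The frame operator of the negative dilates has fibers of finite trace, but these fibers need not be projections, so their trace does not control their rank.

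We phrase our bound in the language that Jury, Martin and Timko used to prove their non-commutative F\&M Riesz theorem \cite[Sections 2 and 3]{JMT}. An inequality $\mu\le\la$ between positive functionals gives a contractive \emph{co-embedding} $E_{\mu,\la}$ of their GNS spaces, and the \emph{Radon--Nikodym derivatives} $E_{\mu,\la}^*E_{\mu,\la}$ of the terms of a sum add up to the identity. In \cite{JMT} these maps transfer a direct sum decomposition of $\la$ to the functionals that it dominates. Here $\la$ will be a sum of negative scales and $\mu$ a single scale. The Parseval condition splits $\la$ as a direct sum. The form $\mu$ need not split, but the trace of its derivative does, and this trace is at most the rank of $\mu$.

In this paper we prove, in Theorem \ref{main}, that $\bigcap_jV_j=\{0\}$ for every Parseval wavelet and every real expansive matrix. For integer matrices, Theorem \ref{mult} shows that the multiplicity function of $V_0$ has mean at most $q/(b-1)$, which is its value for an orthonormal wavelet. Together with \cite{Bow-int}, that theorem already settles Baggett's original question. For real matrices, $V_0$ may be invariant under no non-zero translation at all, and we need two further tools, the Skolem--Mahler--Lech theorem and a measurable version of the Hilbert basis theorem. As applications, Corollary \ref{mra} shows that exponentially decaying Parseval wavelets with integer dilation have finitely many orthonormal scaling functions, and Corollary \ref{compact} determines the matrices for which compactly supported Parseval wavelets exist.

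\section{Background and Notation}

Inner products are linear in the second variable, $\N=\{0,1,2,\dots\}$, and $\hat f(\xi)=\int f(x)e^{-2\pi i x\cdot\xi}\,dx$. We fix an expansive matrix $A$, its transpose $B$, and a Parseval wavelet $\Psi$. We choose Borel representatives of the $\hat\psi_l$ and write $\hat\Psi(\xi):=(\hat\psi_l(\xi))_{l=1}^q\in\C^q$. Note that
\begin{equation}\label{ft}
(D^jT_m\psi_l)^{\wedge}(\xi)=b^{-j/2}e^{-2\pi i m\cdot B^{-j}\xi}\,\hat\psi_l(B^{-j}\xi).
\end{equation}
We will use the following characterization from \cite{CCMW}; see also \cite{HLW}.

\begin{thm}[Chui--Czaja--Maggioni--Weiss]\label{char}
Let $A$ be a real expansive matrix. A finite family $\Psi$ in $L^2(\R^n)$ is a Parseval wavelet if and only if, for every $\alpha\in\bigcup_{j\in\Z}B^j\Z^n$ and almost every $\xi$,
$$ \sum_{j\,:\,\alpha\in B^j\Z^n}\ip{\hat\Psi(B^{-j}\xi)}{\hat\Psi(B^{-j}(\xi+\alpha))}=\delta_{\alpha,0}. $$
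\end{thm}

A field of subspaces of a finite-dimensional space is \emph{measurable} if its field of orthogonal projections is measurable. This property is preserved by sums, intersections, monotone sequential limits, and images and preimages under measurable matrices. A measurable function or field on $\R^n$ which is invariant under a dense group of translations is constant almost everywhere.

\subsection{The positive forms of a Parseval wavelet}

The group $G:=\sum_{j\in\Z}B^j\Q^n$ is countable and $B$-invariant. Hence there is a conull Borel set $\Omega\subseteq\R^n$, invariant under $B^{\pm1}$ and under translation by $G$, on which all the equations of Theorem \ref{char} hold. For $X\subseteq\Omega$, let $\cF(X)$ be the space of complex functions with finite support contained in $X$, and set $\cF:=\cF(\Omega)$.

A \emph{positive form} is a positive semi-definite sesquilinear form $\la$ on $\cF$. We write $\la(c):=\la(c,c)$ and $\la[\xi,\eta]:=\la(\delta_\xi,\delta_\eta)$. The \emph{null space} $\{c\mid\la(c)=0\}$ is a linear subspace. To the scale $j\in\Z$ we attach the positive form
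\begin{equation}\label{form}
\la_j(c):=\sum_{x\in\R^n/B^j\Z^n}\Big\|\sum_{\xi\in x}c(\xi)\hat\Psi(B^{-j}\xi)\Big\|^2 .
\end{equation}
Then $\la_j[\xi,\eta]=0$ unless $\xi-\eta\in B^j\Z^n$. A change of variable and Theorem \ref{char} give
\begin{equation}\label{cov}
\la_{j+i}(c)=\la_j(c\circ B^i)\qquad\mbox{and}\qquad\sum_{j\in\Z}\la_j[\xi,\eta]=\delta_{\xi,\eta},\quad\xi,\eta\in\Omega.
\end{equation}
In particular, $\la_J:=\sum_{j\in J}\la_j$ is a finite positive form for every $J\subseteq\Z$. The next lemma is immediate from these facts.

\begin{lemma}\label{orth}
Let $\xi\ne\eta$ be points of $\Omega$. If the set $\{j\mid\xi-\eta\in B^j\Z^n\}$ is contained in $J$ or is disjoint from $J$, then $\la_J[\xi,\eta]=0$.
\end{lemma}

\begin{defn}
For $c\in\cF$ and a function $f$ on $\R^n$, set $(c,f):=\sum_\xi c(\xi)f(\xi)$. A measurable function $f$ \emph{annihilates} a subspace $P\subseteq\cF$ if, for almost every $\xi$, we have $(c,f)=0$ for all $c\in P\cap\cF(\xi+G)$.
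\end{defn}
Since $G$ is countable, this notion is unaffected by changing $f$ on a null set.

\begin{lemma}\label{annih}
If $f\in V_j$, then $\hat f$ annihilates the null space of $\sum_{i<j}\la_i$. If $f\in\bigcap_jV_j$, then $\hat f$ vanishes almost everywhere outside
$$ \Sigma:=\{\xi\mid\hat\Psi(B^i\xi)\ne0\mbox{ for infinitely many }i>0\}. $$
\end{lemma}
\begin{proof}
The exponential in (\ref{ft}) is constant on the cosets of $B^j\Z^n$. Thus $\la_i(c)=0$ implies that $(c,(D^iT_m\psi_l)^\wedge)=0$ for all $m$ and $l$. If $f\in V_j$, then a sequence of linear combinations of these functions, with $i<j$, converges to $\hat f$ almost everywhere, and hence at every point of almost every coset of $G$. This proves the first statement. For the second, if $\xi\in\Omega\setminus\Sigma$, then $\delta_\xi$ is a null vector of $\sum_{i<j}\la_i$ for some $j$.
\end{proof}

\subsection{Types of dilation}

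\begin{defn}\label{types}
The matrix $A$ is of \emph{irrational type} if no power $B^j$ with $j\neq0$ is a rational matrix. Otherwise, let $k\ge1$ be least such that $C:=B^k$ is rational. We say that $A$ is of \emph{integral type} if the characteristic polynomial of $C$ has integer coefficients, and of \emph{fractional type} if it does not.
\end{defn}
For $n=1$, the dilations $\pi$ and $1+\sqrt2$ are of irrational type, $3/2$ is of fractional type, and $2$ and $\sqrt2$ are of integral type.

\section{Order structure and rank of positive forms}

Let $\la$ be a positive form and let $X\subseteq\Omega$ be countable. Let $\cH(\la,X)$ be the Hilbert space obtained by completing $\cF(X)$ modulo the null vectors of $\la$, and set $\rk(\la,X):=\dim\cH(\la,X)$. If $0\le\mu\le\la$, then the identity map of $\cF(X)$ induces a contractive co-embedding
$$ E_{\mu,\la}:\cH(\la,X)\to\cH(\mu,X). $$
We denote the trace of the corresponding Radon--Nikodym derivative by
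$$ t(\mu,\la,X):=\mathrm{tr}\,(E_{\mu,\la}^*E_{\mu,\la})\in[0,\infty]. $$
The Gram--Schmidt process gives an orthonormal basis $(e_p)$ of $\cH(\la,X)$ represented by elements of $\cF(X)$, and for any such basis,
\begin{equation}\label{trace}
t(\mu,\la,X)=\sum_p\mu(e_p).
\end{equation}

\begin{lemma}\label{RN}
Let $0\le\mu\le\la$ and let $X\subseteq\Omega$ be countable.
\begin{enumerate}
\item[(a)] $t(\mu,\la,X)\le\rk(\mu,X)$.
\item[(b)] If $\la=\sum_j\nu_j$ is a countable sum of positive forms, then $\rk(\la,X)=\sum_jt(\nu_j,\la,X)$.
\item[(c)] If $X$ is the disjoint union of $X_1,\dots,X_r$, and $\la[\xi,\eta]=0$ whenever $\xi,\eta$ lie in different $X_a$, then $t(\mu,\la,X)=\sum_at(\mu,\la,X_a)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The operator $E_{\mu,\la}^*E_{\mu,\la}$ is a positive contraction of rank at most $\rk(\mu,X)$.

(b) Sum the identity $\sum_j\nu_j(e_p)=\la(e_p)=1$ over $p$.

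(c) The space $\cH(\la,X)$ is the orthogonal direct sum of the spaces $\cH(\la,X_a)$. Apply (\ref{trace}) to a union of orthonormal bases of the summands.
\end{proof}

Part (c) assumes no orthogonality with respect to $\mu$. It allows the bound in (a) to be shared among many sets $X_a$, as in the next proposition.

\begin{prop}\label{rank}
Let $\La\subseteq G$ be a lattice in a linear subspace $H\subse\R^n$, and let $J\subseteq\Z$. For each $j\in J$, let $F_j\subseteq H\cap G$ be a non-empty finite set whose elements are distinct modulo $\La$. Suppose that
$$ \la_J[\xi,\eta]=0\quad\mbox{whenever}\quad\xi-\eta\in\alpha-\alpha'+\La\ \mbox{ with distinct }\alpha,\alpha'\in F_j. $$
Let $n_j$ be the number of cosets of $B^j\Z^n$ that meet $F_j+\La$. Then, for almost every $\xi_0$, the mean of $\xi\mapsto\rk(\la_J,\xi+\La)$ over the torus $(\xi_0+H)/\La$ is at most
$$ q\sum_{j\in J}\frac{n_j}{|F_j|}. $$
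\end{prop}
\begin{proof}
Set $t_j(\xi):=t(\la_j,\la_J,\xi+\La)$ for $\xi\in\Omega$. This function is $\La$-periodic. It is Borel by (\ref{trace}), since the Gram--Schmidt process applied to $(\delta_{\xi+\gamma})_{\gamma\in\La}$, in a fixed order, has Borel coefficients.

By (\ref{form}), the form $\la_j$ has rank at most $q$ on each coset of $B^j\Z^n$. Parts (c) and (a) of Lemma \ref{RN} therefore give
$$ \sum_{\alpha\in F_j}t_j(\xi+\alpha)=t(\la_j,\la_J,\xi+F_j+\La)\le\rk(\la_j,\xi+F_j+\La)\le qn_j. $$
For almost every $\xi_0$, the set $\Omega$ is conull in $\xi_0+H$. Integrating over the torus, we find that $t_j$ has mean at most $qn_j/|F_j|$. Now sum over $j$ and apply Lemma \ref{RN}(b).
\end{proof}

If $V$ is the closed shift-invariant space generated by a sequence $(g_i)$, then its \emph{multiplicity function} is
$$ m_V(\xi):=\dim\bigvee_i\big(\hat g_i(\xi+p)\big)_{p\in\Z^n}, $$
where the span is taken in $\ell^2(\Z^n)$. Up to null sets it does not depend on the generators. If $m_V=r<\infty$ almost everywhere, then $V$ has an orthonormal basis consisting of the integer translates of $r$ functions \cite{Bow-SI}.

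\begin{thm}\label{mult}
If $A$ has integer entries, then $V_0$ is shift-invariant and
$$ \int_{[0,1]^n}m_{V_0}(\xi)\,d\xi\le\frac{q}{b-1}. $$
\end{thm}
\begin{proof}
Shift-invariance is well known. A vector $f$ is orthogonal to $V_0$ exactly when its frame coefficients at the scales $j\ge0$ have square sum $\|f\|^2$, and integer translations permute the frame vectors at each of these scales.

Since $D^{-i}T_m=T_{A^im}D^{-i}$, it follows that $V_0$ is the shift-invariant space generated by the functions $D^{-i}\psi_l$, $i\ge1$. Thus $m_{V_0}(\xi)$ is the rank of the infinite matrix
\begin{equation}\label{matrix}
\big[\hat\psi_l(B^i(\xi+p))\big]_{(i,l),\,p},\qquad i\ge1,\quad1\le l\le q,\quad p\in\Z^n.
\end{equation}
Let $J$ be the set of negative integers. As $\Z^n\subseteq B^j\Z^n$ for $j\in J$, the rank of (\ref{matrix}) equals $\rk(\la_J,\xi+\Z^n)$.

For $j\ge0$ we have $B^j\Z^n\subseteq\Z^n$, so Lemma \ref{orth} gives $\la_J[\xi,\eta]=0$ when $\xi-\eta\notin\Z^n$. Apply Proposition \ref{rank} with $\La=\Z^n$, taking for $F_{-i}$ a set of representatives of $B^{-i}\Z^n/\Z^n$. Then $n_{-i}=1$ and $|F_{-i}|=b^i$, and the bound is $q\sum_{i\ge1}b^{-i}$.
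\end{proof}

\begin{remark}
For an orthonormal wavelet, $m_{V_0}$ is the sum of the squared moduli of the entries of (\ref{matrix}), whose mean is exactly $q/(b-1)$. Thus Theorem \ref{mult} is sharp. The study of the columns of (\ref{matrix}) for orthonormal wavelets goes back to Auscher \cite{Auscher}.
\end{remark}

\section{Dilations of irrational and fractional type}

In this section we show that the set $\Sigma$ of Lemma \ref{annih} is null unless $A$ is of integral type. We use the Skolem--Mahler--Lech theorem in the following form \cite{Lech}. Let $\theta_1,\dots,\theta_s$ be non-zero complex numbers such that no $\theta_a/\theta_{a'}$, $a\ne a'$, is a root of unity, and let $p_1,\dots,p_s$ be complex polynomials. Then $m\mapsto\sum_ap_a(m)\theta_a^m$ either vanishes on $\Z$ or has finitely many integer zeros.

\begin{lemma}\label{SML}
If $A$ is of irrational type, then there is a non-zero $\alpha\in\Z^n$ such that $B^j\alpha\in\Q^n$ for only finitely many $j\in\Z$.
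\end{lemma}
\begin{proof}
Let field automorphisms of $\C$ act entrywise on matrices. We first find an automorphism $\sigma$ with $\sigma(B)^j\ne B^j$ for all $j\ne0$. Suppose instead that every automorphism fixes some positive power of $B$. Let $K$ be the field generated by the entries of $B$. Choose an automorphism which sends a transcendence basis of $K$ to a set that is algebraically independent over $K$. The elements of $K$ which it fixes are algebraic, so some positive power $B'$ of $B$ has algebraic entries. The matrix $B'$ has finitely many conjugates $B''$, and each of them satisfies $(B'')^j=(B')^j$ for some $j>0$. Taking a common multiple of these exponents, we obtain a power of $B'$ which is fixed by all automorphisms. This power is rational, a contradiction.

Fix such a $\sigma$. Choose $p\ge1$ so that the $p$th powers of the eigenvalues of $B$ and $\sigma(B)$ generate a torsion-free group. For $0\le r<p$, the set
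$$ \{\alpha\in\Q^n\mid\sigma(B)^j\alpha=B^j\alpha\mbox{ for all }j\equiv r\bmod p\} $$
is a proper subspace of $\Q^n$. Choose $\alpha\in\Z^n$ outside these $p$ subspaces. For each $r$, some coordinate of $m\mapsto(\sigma(B)^{pm+r}-B^{pm+r})\alpha$ is not identically zero, and so has finitely many zeros by the Skolem--Mahler--Lech theorem. Finally, $B^j\alpha\in\Q^n$ implies that $\sigma(B)^j\alpha=\sigma(B^j\alpha)=B^j\alpha$.
\end{proof}

The next proof extends the observation, used in \cite{CS,Bow-Daub}, that irrational dilations force translates of $\hat\Psi$ to be pointwise orthogonal.

\begin{prop}\label{irr}
If $A$ is of irrational type, then $\Sigma$ is null.
\end{prop}
\begin{proof}
Take $\alpha$ as in Lemma \ref{SML}. The set $J:=\{j\mid\alpha\in B^j\Q^n\}$ is finite and contains $0$. Replacing $\alpha$ by a multiple, we may assume that $\alpha\in B^j\Z^n$ for all $j\in J$. For every integer $m\neq0$, we then have $m\alpha\in B^j\Z^n$ if and only if $j\in J$.

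Let $\xi\in\Omega$. By Theorem \ref{char}, the vectors $(\hat\Psi(B^{-j}\eta))_{j\in J}\in\C^{q|J|}$, for $\eta\in\xi+\Z\alpha$, are pairwise orthogonal. Hence $S:=\{\hat\Psi\ne0\}$ contains at most $q|J|$ points of $\xi+\Z\alpha$. It follows that $B^{-i}S$ meets almost every line parallel to $B^{-i}\alpha$ in a set of length at most $q|J|\,\|B^{-i}\alpha\|$. By Fubini's theorem, its intersection with a fixed ball has measure $O(\|B^{-i}\alpha\|)$. This is summable over $i>0$, because $B$ is expansive. By the Borel--Cantelli lemma, $\Sigma=\limsup_iB^{-i}S$ is null.
\end{proof}

\begin{prop}\label{frac}
If $A$ is of fractional type, then $\Sigma$ is null.
\end{prop}
\begin{proof}
The characteristic polynomial of $C=B^k$ has a monic irreducible factor $p\in\Q[x]\setminus\Z[x]$. Choose a non-zero $w\in\Q^n$ with $p(C)w=0$. Let $W:=\Q[C]w$, and let $H$ be its real span. We identify $W$ with the number field $\Q[x]/(p)$, so that $C$ acts as multiplication by a generator $\theta$ which is not an algebraic integer.

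For each $j$, the rational subspace $W\cap B^j\Q^n$ is $C$-invariant, so it is either $\{0\}$ or $W$. The set $I$ of those $j$ for which it is $W$ is a union of residue classes modulo $k$, and contains $k\Z$. For $j\in I$, the group $L_j:=W\cap B^j\Z^n$ is a lattice in $H$, and $L_{j+k}=\theta L_j$. Let $\La\subseteq W$ be the fractional ideal generated by the $L_j$ with $j\in I$ and $0\le j<k$. It is a lattice in $H$, commensurable with every $L_j$.

Suppose that $\alpha\in L_j\cap L_{j'}$ with $j'<0\le j$. Then $\alpha=\theta^iu=\theta^{-i'}u'$ for some $u,u'\in\La$ and $i,i'\ge0$. Let $v$ be the valuation at any prime ideal. If $v(\theta)\geq0$ then $v(\alpha)\ge v(u)$, and otherwise $v(\alpha)\ge v(u')$. Hence $\alpha\in\La$. Setting $J:=\{j\in I\mid j<0\}$, we conclude from Lemma \ref{orth} that
$$ \la_J[\xi,\eta]=0\quad\mbox{whenever}\quad\xi-\eta\in W\setminus\La. $$
Apply Proposition \ref{rank}, taking for $F_j$ a set of representatives of $(L_j+\La)/\La$. Here
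$$ \frac{n_j}{|F_j|}=\frac{[L_j+\La:L_j]}{[L_j+\La:\La]}=\frac{\mathrm{vol}(H/L_j)}{\mathrm{vol}(H/\La)}, $$
which is summable over $J$ because $|\det(C|_H)|>1$. Thus there is a constant $K<\infty$ such that $\rk(\la_J,\xi+\La)$ has mean at most $K$ on almost every coset of $H$.

Let $\Sigma_0:=\{\xi\mid\hat\Psi(C^i\xi)\ne0\mbox{ for infinitely many }i>0\}$. We claim that
\begin{equation}\label{count}
|\Sigma_0\cap(\xi+\La)|\le\rk(\la_J,\xi+\La),\qquad\xi\in\Omega.
\end{equation}
Let $c$ be a null vector of $\la_J$ supported in $\Sigma_0\cap(\xi+\La)$. Some valuation $v$ has $v(\theta)<0$, and $v$ is bounded below on $L_0$. A non-zero element of $W$ therefore belongs to $\theta^{-i}L_0=W\cap C^{-i}\Z^n$ for only finitely many $i>0$. So for all large $i$, the points in the support of $c$ lie in distinct cosets of $C^{-i}\Z^n$, and
$$ 0=\la_{-ki}(c)=\sum_\eta|c(\eta)|^2\|\hat\Psi(C^i\eta)\|^2. $$
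By the definition of $\Sigma_0$ this forces $c=0$, which proves (\ref{count}).

Let $M$ be the essential supremum, over $\xi_0$, of the volume of $\Sigma_0\cap(\xi_0+H)$ in $\xi_0+H$. By (\ref{count}), $M\le K\,\mathrm{vol}(H/\La)<\infty$. Since $C\Sigma_0=\Sigma_0$ and $CH=H$, we also have $M=|\det(C|_H)|\,M$. Hence $M=0$. Thus $\Sigma_0$ is null, and so is $\Sigma=\bigcup_{r=0}^{k-1}B^{-r}\Sigma_0$.
\end{proof}

\section{Spaces of negative dilates}

We can now state the solution of Baggett's problem.

\begin{thm}[Intersection theorem]\label{main}
For every real expansive matrix $A$ and every Parseval wavelet $\Psi$ with dilation $A$,
$$ \bigcap_{j\in\Z}V_j=\{0\}. $$
\end{thm}

For irrational and fractional types this follows from the previous section. Until the proof is complete, we assume that $A$ is of integral type, with $k$ and $C=B^k$ as in Definition \ref{types}. We will bound the rank separately for each residue class of scales modulo $k$, and then remove these classes one at a time.

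By the Cayley--Hamilton theorem, $\La:=\sum_{i\ge0}C^i\Z^n$ is a lattice in $\R^n$. It satisfies $\Z^n\subseteq\La\subseteq\Q^n$ and $C\La\subseteq\La$. For $j\in\Z$ and $\xi\in\Omega$, set
$$ \La_j:=B^j\La,\qquad\mu_j:=\sum_{i\ge1}\la_{j-ki},\qquad\rho(\xi):=\rk(\mu_0,\xi+\La). $$
By (\ref{cov}), $\rk(\mu_j,\xi+\La_j)=\rho(B^{-j}\xi)$.

\begin{lemma}\label{integrable}
The function $\rho$ is integrable on $\R^n/\La$.
\end{lemma}
\begin{proof}
Set $W_0:=\{0\}$ and $W_r:=\Q^n\cap B^r\Q^n$ for $0<r<k$. These subspaces of $\Q^n$ are $C$-invariant, and they are proper by the minimality of $k$. Let $\alpha\in\Q^n$ lie outside $\La$ and outside all of the $W_r$. Then $\alpha\in B^j\Z^n$ is possible only when $j$ is a negative multiple of $k$. By Lemma \ref{orth}, $\mu_0[\xi,\eta]=0$ whenever $\xi-\eta$ is such an $\alpha$.

For $i\ge1$, choose a maximal set $F_{-ki}\subseteq C^{-i}\La$ such that no difference of two distinct elements lies in $\bigcup_r(\La+W_r)$. These sets satisfy the hypothesis of Proposition \ref{rank}, with $J=\{-k,-2k,\dots\}$, and
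$$ n_{-ki}\le[C^{-i}\La:C^{-i}\Z^n]=[\La:\Z^n]. $$
The map $C_r$ induced by $C$ on $\Q^n/W_r$ is expansive and maps the image of $\La$ into itself, so $|\det C_r|\ge2$. The subgroup $C^{-i}\La\cap(\La+W_r)$ has index $|\det C_r|^i\ge2^i$ in $C^{-i}\La$. By maximality, the translates of these $k$ subgroups by $F_{-ki}$ cover $C^{-i}\La$. Hence $|F_{-ki}|\ge2^i/k$, and $\rho$ has mean at most $qk[\La:\Z^n]$.
\end{proof}

Let $N_j\subseteq\cF$ be the span of those null vectors of $\mu_j$ which are supported in a single coset of $\La_j$. This space is closed under restriction to any union of cosets of $\La_j$. Since $\mu_{j-k}\le\mu_j$ and $\La_j\subseteq\La_{j-k}$, we have
\begin{equation}\label{hered}
N_j\subseteq N_{j-k}.
\end{equation}
For a finite set $X\subseteq G$, the space $N_j\cap\cF(\xi+X)$ is the kernel of the matrix $(\mu_j[\xi+\alpha,\xi+\alpha'])_{\alpha,\alpha'\in X}$, with the entries for $\alpha-\alpha'\notin\La_j$ replaced by zero. It is thus a measurable field of subspaces of $\C^X$.

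\begin{defn}
For $0\le s\le k$, let $Y_s$ be the space of all $f\in L^2(\R^n)$ which annihilate $N_0\cap\dots\cap N_{s-1}$. The empty intersection is $\cF$, so that $Y_0=\{0\}$. Set
$$ \Delta f:=f\circ C\qquad\mbox{and}\qquad U_s:=\bigcap_{i\ge0}\Delta^iY_s. $$
\end{defn}

We have $(c,\Delta f)=(c\circ C^{-1},f)$, and by (\ref{cov}), $c\in N_{j-k}$ if and only if $c\circ C^{-1}\in N_j$. Consequently,
\begin{equation}\label{shifted}
\Delta^iY_s=\Big\{f\in L^2(\R^n)\ \Big|\ f\mbox{ annihilates }\bigcap_{0\le r<s}N_{r-ki}\Big\}.
\end{equation}
By (\ref{hered}) these spaces decrease with $i$, and so $\Delta U_s=U_s$.

The middle part of the next proof follows the standard derivation of the Hilbert basis theorem from Dickson's lemma. That lemma states that every subset of $\N^m$ has finitely many minimal elements for the coordinatewise order.

\begin{prop}\label{codim}
For $0\le s<k$, the space $U_{s+1}\cap Y_s$ has finite codimension in $U_{s+1}$.
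\end{prop}
\begin{proof}
Set
$$ P:=N_0\cap\dots\cap N_{s-1},\qquad N:=\bigcup_{i\ge0}N_{s-ki},\qquad\Gamma:=\bigcup_{i\ge0}\La_{s-ki}. $$
Both unions are increasing, and the group $\Gamma$ is dense in $\R^n$ because $C^{-i}\to0$. By (\ref{hered}) and (\ref{shifted}), every element of $U_{s+1}$ annihilates $P\cap N$.

Let $G_1:=\Gamma+\La_0+\dots+\La_{s-1}\subseteq G$. Since $G_1/\Gamma$ is finitely generated, we can write $G_1=\Gamma'\oplus Z$, where $\Gamma'$ contains $\Gamma$ with finite index and $Z\cong\Z^m$ for some $m\ge0$. The space $P$ is closed under restriction to cosets of $G_1$, and $N$ is closed under restriction to unions of cosets of $\Gamma'$. Let $M(\xi)$ be the image of $\cF(\xi+\Gamma')$ in $\cF/N$. The image of $\cF(\xi+G_1)$ is then the direct sum $\bigoplus_{\beta\in Z}M(\xi+\beta)$.

For a finite set $\Phi\subseteq Z$, define
$$ P_\Phi(\xi):=\{c\in P\cap\cF(\xi+G_1)\mid c\mbox{ restricted to the complement of }\xi+\Phi+\Gamma'\mbox{ lies in }N\}, $$
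and let $R_\Phi(\xi)$ be its image in $\cF/N$. Thus $R_\Phi(\xi)$ consists of those elements in the image of $P\cap\cF(\xi+G_1)$ whose components vanish for $\beta\notin\Phi$. Note that $R_\Phi(\xi+\gamma)=R_{\Phi+\gamma}(\xi)$ for $\gamma\in Z$.

The spaces $M(\xi)$, $P_\Phi(\xi)$ and $R_\Phi(\xi)$ depend only on the coset $\xi+\Gamma'$. By exhausting $G_1$ with finite sets, we see that $\dim M(\xi)$ and $\dim R_\Phi(\xi)$ are increasing limits of measurable functions. They are therefore constant almost everywhere. We discard a $G$-invariant null set outside of which all of them are constant.

We first show that $d:=\dim M(\xi)$ is finite. A finite subset of $\Gamma$ lies in $\La_{s-ki}$ for all large $i$. Hence the image of $\cF(\xi+\Gamma)$ in $\cF/N$ has dimension at most
$$ \liminf_{i\to\infty}\rk(\mu_{s-ki},\xi+\La_{s-ki})=\liminf_{i\to\infty}\rho(C^iB^{-s}\xi). $$
Since $C$ preserves Haar measure on $\R^n/\La$, this is finite almost everywhere by Lemma \ref{integrable} and Fatou's lemma. As $\Gamma'/\Gamma$ is finite, $d<\infty$.

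Next, we claim that there is a finite set $\Phi\subseteq Z$ such that
\begin{equation}\label{gen}
\mbox{the image of }P\cap\cF(\xi+G_1)\mbox{ in }\cF/N\mbox{ equals }\sum_{\gamma\in Z}R_\Phi(\xi+\gamma).
\end{equation}
Identify $Z$ with $\Z^m$, and well-order $\N^m$ first by total degree and then lexicographically. Let $[\beta]$ be the finite initial segment with largest element $\beta$. Let $\ell(\beta)$ be the dimension of the space of $\beta$-components of the elements of $R_{[\beta]}(\xi)$. Then
$$ \ell(\beta)=\dim R_{[\beta]}(\xi)-\dim R_{[\beta]\setminus\{\beta\}}(\xi)\le d, $$
and this does not depend on $\xi$. For $\gamma\in\N^m$ we have $[\beta]+\gamma\subseteq[\beta+\gamma]$, so that
\begin{equation}\label{incl}
R_{[\beta]}(\xi+\gamma)\subseteq R_{[\beta+\gamma]}(\xi).
\end{equation}
Taking components in $M(\xi+\beta+\gamma)$ gives $\ell(\beta)\le\ell(\beta+\gamma)$. By Dickson's lemma, there is a finite initial segment $\Phi$ which contains all coordinatewise minimal elements of each of the sets $\{\ell\ge t\}$, $0\le t\le d$.

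Any $\beta\in\N^m$ can now be written as $\beta_0+\gamma$, with $\beta_0\in\Phi$, $\gamma\in\N^m$ and $\ell(\beta_0)=\ell(\beta)$. By (\ref{incl}) and equality of dimensions, $R_{[\beta_0]}(\xi+\gamma)$ and $R_{[\beta]}(\xi)$ have the same projection to $M(\xi+\beta)$. Therefore
$$ R_{[\beta]}(\xi)\subseteq R_\Phi(\xi+\gamma)+R_{[\beta]\setminus\{\beta\}}(\xi). $$
Induction along the well-order shows that $R_{[\beta]}(\xi)$ lies in the sum in (\ref{gen}), for all $\beta$ and $\xi$. If $\Phi'\subseteq Z$ is any finite set, then $\Phi'+\gamma\subseteq[\beta]$ for suitable $\gamma$ and $\beta$, and so $R_{\Phi'}(\xi)\subseteq R_{[\beta]}(\xi-\gamma)$. This proves (\ref{gen}).

Finally, let $E\subseteq U_{s+1}$ be a finite-dimensional subspace, and fix Borel representatives of a basis of $E$. Set
$$ E(\xi):=\{f\in E\mid(c,f)=0\mbox{ for all }c\in P_\Phi(\xi)\}. $$
For almost every $\xi$, each $f\in E$ vanishes on $P\cap N\cap\cF(\xi+G_1)$, and so defines a linear functional on the space in (\ref{gen}). Hence $E(\xi)$ has codimension at most $\dim R_\Phi(\xi)\le d|\Phi|$ in $E$. The field $E(\xi)$ is a decreasing limit of measurable fields and is $\Gamma'$-invariant. It is thus almost everywhere equal to a fixed subspace $E'$.

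By (\ref{gen}), each $f\in E'$ vanishes on $P\cap\cF(\xi+G_1)$ for almost every $\xi$. Since $G$ is countable and $P$ is closed under restriction to cosets of $G_1$, such an $f$ annihilates $P$. That is, $E'\subseteq Y_s$. The bound $d|\Phi|$ does not depend on $E$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $A$ is of irrational or fractional type, combine Lemma \ref{annih} with Proposition \ref{irr} or Proposition \ref{frac}.

Let $A$ be of integral type. We show by induction that $U_s=\{0\}$ for $0\le s\le k$. This is clear for $s=0$. Suppose that $s<k$ and $U_s=\{0\}$. Since $\Delta$ maps $U_{s+1}$ bijectively onto itself, the decreasing subspaces
$$ \Delta^i(U_{s+1}\cap Y_s)=U_{s+1}\cap\Delta^iY_s,\qquad i\ge0, $$
all have the same codimension in $U_{s+1}$. This codimension is finite by Proposition \ref{codim}, so the subspaces coincide with their intersection, which is $U_{s+1}\cap U_s=\{0\}$. Hence $U_{s+1}$ is finite-dimensional.

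On the Fourier side, $\Delta$ is a scalar multiple of $D^{-k}$. The unitaries $D^j$ tend weakly to zero as $j\to\infty$, because $\|D^jf\|_1=b^{-j/2}\|f\|_1$ for $f\in L^1\cap L^2$. Thus $\Delta$ has no eigenvectors, and its finite-dimensional invariant subspace $U_{s+1}$ is $\{0\}$.

Now let $f\in\bigcap_jV_j$. For each $i\geq0$ we have $\sum_{j<-ki}\la_j=\sum_{r=0}^{k-1}\mu_{r-ki}$, so the null space of this form contains $\bigcap_{0\le r<k}N_{r-ki}$. By Lemma \ref{annih} and (\ref{shifted}), $\hat f\in U_k=\{0\}$.
\end{proof}

\begin{remark}
When $k=1$, only the case $s=0$ of Proposition \ref{codim} is needed. There $Z=\{0\}$, and the argument reproves the case of the intersection theorem of \cite{Bow-int} that we require. When $k>1$, it would not suffice to treat the residue classes of scales separately, because intersections of decreasing subspaces do not commute with closed sums.
\end{remark}

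The following corollary removes the hypothesis of trivial intersection from the result of \cite{BR-mra} on compactly supported wavelets, and extends it to several generators and variables.

\begin{cor}\label{mra}
Let $A$ be an expansive integer matrix and let $\Psi$ be a Parseval wavelet. Then $(V_j)$ is a GMRA. If $e^{\epsilon|x|}\psi_l\in L^2(\R^n)$ for some $\epsilon>0$ and all $l$, then $V_0$ has an orthonormal basis consisting of the integer translates of $r$ functions, where $1\le r\le q/(b-1)$. In particular, when $q=1$ and $b=2$, such a wavelet determines a classical multiresolution analysis.
\end{cor}
\begin{proof}
The first statement follows from Theorems \ref{mult} and \ref{main}. Under the decay hypothesis, every minor of (\ref{matrix}) is real analytic in $\xi$. It therefore vanishes either identically or only on a null set. Hence $m_{V_0}$ is almost everywhere equal to a constant $r$. We have $r\ge1$ since $V_0\ne\{0\}$, and $r\le q/(b-1)$ by Theorem \ref{mult}.
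\end{proof}

\begin{cor}\label{compact}
A real expansive matrix $A$ admits a compactly supported Parseval wavelet if and only if it is of integral type.
\end{cor}
\begin{proof}
If $\Psi$ has compact support, then $\hat\Psi\ne0$ almost everywhere, so $\Sigma$ is conull. Propositions \ref{irr} and \ref{frac} exclude the other two types.

Conversely, suppose that $A$ is of integral type. Then $\Gamma:=\sum_{i\ge0}A^{ki}\Z^n$ is a lattice which contains $\Z^n$ and satisfies $A^k\Gamma\subseteq\Gamma$. Every expansive integer matrix admits a compactly supported Parseval wavelet \cite{GR}. Applying this in a basis of $\Gamma$, we obtain finitely many compactly supported functions $\phi_a$ such that $\{D^{kj}T_\gamma\phi_a\mid j\in\Z,\ \gamma\in\Gamma\}$ is a Parseval frame. Let $\Psi$ consist of the functions $k^{-1/2}T_\gamma\phi_a$, where $\gamma$ runs through representatives of $\Gamma/\Z^n$. The system generated by $\Psi$ is the union of $k$ unitary images of that frame, each scaled by $k^{-1/2}$.
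\end{proof}

\section{Two examples}

The frames constructed in \cite{BR-mra} show that tightness cannot be dropped from Theorem \ref{main}. Our first example shows that finiteness of $\Psi$ cannot be dropped either. Let $n=1$ and $A=2$, and set
$$ g(\xi):=\big(e^{-|\xi|}-e^{-2|\xi|}\big)^{1/2},\qquad\hat\psi_l:=g\,1_{[l,l+1)},\quad l\in\Z. $$

\begin{claim}
The family $(\psi_l)_{l\in\Z}$ generates a Parseval frame and $\sum_l\|\psi_l\|^2=1$, but $V_j=L^2(\R)$ for all $j$.
\end{claim}
\begin{proof}
Expanding in Fourier series on each interval $[l,l+1)$ gives
$$ \sum_{l,m}|\ip{D^jT_m\psi_l}{f}|^2=\int|\hat f(\xi)|^2g(2^{-j}\xi)^2\,d\xi. $$
The series $\sum_jg(2^{-j}\xi)^2$ telescopes to $1$ for $\xi\neq0$, and $\int g^2=1$. Since $g>0$ almost everywhere, no non-zero $f$ is orthogonal to all the frame vectors of a single scale.
\end{proof}

Our second example shows that the theory of shift-invariant spaces does not apply directly to $V_0$ for real dilations. Let $n=1$ and $A=\sqrt2$, and let $h:=1_{[0,1/2)}-1_{[1/2,1)}$ be the Haar function.

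\begin{claim}
The function $\psi:=2^{-1/2}h$ is a Parseval wavelet for $A$, and $T_yV_0\not\subseteq V_0$ for every real $y\ne0$.
\end{claim}
\begin{proof}
The even scales and the odd scales each form an orthonormal basis multiplied by $2^{-1/2}$, so $\psi$ is a Parseval wavelet. Every element of $V_0$ is constant on the complementary intervals of $S:=\Z\cup2^{-1/2}\Z$. Every point of $S$ is a jump of some frame vector at scale $-1$ or $-2$. Hence $T_yV_0\subseteq V_0$ implies that $y+S\subseteq S$. The set $y+\Z$ has at most one point in $2^{-1/2}\Z$, so $y\in\Z$. Similarly $y\in2^{-1/2}\Z$, and therefore $y=0$.
\end{proof}

\end{document}
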